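\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\leaves}{\mathcal{L}}
\newcommand{\ptn}{\mathcal{P}}
\newcommand{\qtn}{\mathcal{Q}}
\newcommand{\conf}{\mathcal{C}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lca}{lca}
\DeclareMathOperator{\un}{un}

\title{A Rounding Based $(5/4+\eps)$-Approximation Algorithm\\ for Maximum Agreement Forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\eps>0$, we give a deterministic polynomial-time $(5/4+\eps)$-approximation algorithm for the Maximum Agreement Forest problem on two rooted binary trees, and hence for the rooted Subtree Prune-and-Regraft (rSPR) distance. The best previous ratio was $2$. The algorithm cuts one tree into small groups of leaves, rounds a configuration linear program independently on each group, and removes the resulting overlaps in the other tree by a parsimony computation. The same guarantee holds for two unrooted trees, that is, for the Tree Bisection and Reconnection (TBR) distance, where the best previous ratio was $3$. For rooted trees we also give a combinatorial $3/2$-approximation algorithm that runs in quadratic time, and we show that the linear program of Olver, Schalekamp, van der Ster, Stougie and van Zuylen has integrality gap at most $3/2$.
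\end{abstract}

\medskip\noindent\textbf{Keywords:} Maximum agreement forest, phylogenetic tree, SPR distance, TBR distance, randomized rounding.

\medskip\noindent\textbf{MSC:} 68W25, 90C27, 92D15.

\section{Introduction}

A phylogenetic tree records a hypothesis about the descent of a set of species, which label its leaves. Trees inferred from different genes often disagree, for instance because of hybridization or horizontal gene transfer. One measure of the disagreement between two rooted trees is the rooted Subtree Prune-and-Regraft (rSPR) distance: the number of times that a subtree must be detached and reattached to turn one tree into the other.

Algorithms for this distance work with the Maximum Agreement Forest problem (MAF) of Hein, Jiang, Wang and Zhang~\cite{Hein}. Given two rooted binary trees on the same $n$ leaves, it asks how few edges can be deleted from each so that the two remaining forests have the same leaf sets with the same shapes. Bordewich and Semple~\cite{BS} proved that, with a suitable treatment of the root, this number is the rSPR distance, and that it is NP-hard to compute. It is also APX-hard~\cite{Rodrigues03}. For unrooted trees the analogous number is the Tree Bisection and Reconnection (TBR) distance~\cite{AS}.

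The approximation ratio for rooted MAF went from $5$~\cite{Bonet} to $3$~\cite{BMS,RSW,WZ}, then to $5/2$~\cite{Shi} and $7/3$~\cite{CMW}. Ratio $2$ was reached by Schalekamp, van Zuylen and van der Ster~\cite{SZS}, and with different methods by Chen, Harada and Wang~\cite{CHW}. The work closest to ours is that of Olver, Schalekamp, van der Ster, Stougie and van Zuylen~\cite{OSSSZ}. They obtain ratio $2$ in quadratic time, and analyze their algorithm through a linear program whose integrality gap they place between $5/4$ and $2$. They also suggest that LP rounding might lead to a better ratio. To our knowledge the factor $2$ has not been improved since; see the recent overview in~\cite{Shi26}. For two unrooted trees the best known ratio is $3$~\cite{WZ,DIJZ}. For arbitrarily many trees it is $3$ in the rooted case and $4$ in the unrooted case~\cite{CSW,DIJZ}.

Our main result is a deterministic $(5/4+\eps)$-approximation algorithm for MAF with running time $2^{O(1/\eps)}n^{O(1)}$ (Theorem~\ref{thm:main}). It extends to any fixed number $t\ge2$ of rooted or unrooted binary trees, with ratio $(t+3)/4+\eps$ (Theorem~\ref{thm:general}). This gives ratio $5/4+\eps$ for the TBR distance, and improves the known ratios for up to $8$ rooted or $12$ unrooted trees. The dependence on $\eps$ is large, so we also give a simple $3/2$-approximation algorithm for two rooted trees that matches the quadratic running time of~\cite{OSSSZ}. Its analysis bounds the integrality gap of their linear program by $3/2$ (Theorem~\ref{thm:fast}).

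Like the algorithm of~\cite{OSSSZ}, both of ours work with partitions of the leaves that come from deleting edges of the second tree. Unlike it, they first choose such a partition in which every set already has the same shape in both trees, while allowing the sets to overlap in the first tree. The cheapest way to remove these overlaps can then be found exactly, with Fitch's parsimony algorithm~\cite{Fitch}. The main work is to bound the cost of this repair. We prove that if the partition is assembled from independent random choices that cover each node at most once in expectation, then the repair raises the expected cost by at most a quarter.

Several ingredients are borrowed. Our preprocessing uses the subtree and chain reductions of~\cite{AS,BS}, which were extended to many trees in~\cite{KMI}. Cutting an instance into pieces of bounded size is a standard device~\cite{LT}. Connections between parsimony and tree rearrangements appear in~\cite{BB,FK}, and Mestel et al.~\cite{MCKM} branch on overlaps in their exact algorithms. The random priorities in our analysis are inspired by min-wise hashing~\cite{Broder}, the rounding of Kleinberg and Tardos~\cite{KT}, and contention resolution schemes~\cite{CVZ}.

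\paragraph*{Outline.} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} presents the main algorithm and shows that its output is feasible, and Section~\ref{sec:analysis} proves the ratio $5/4+\eps$. Section~\ref{sec:fast} contains the quadratic-time algorithm and the bound on the integrality gap. Section~\ref{sec:general} treats unrooted trees and more than two trees. The appendices derandomize the main algorithm and show that the analysis of its random rounding step is tight.

\section{Preliminaries}\label{sec:prelim}

An instance of MAF is a pair $T_1,T_2$ of rooted binary trees with a common set $\leaves$ of $n$ leaves. We write $V_i$ for the node set of $T_i$, and $\leaves(v)$ for the set of leaves at or below a node $v$. For nonempty $A\subseteq\leaves$, let $T_i[A]$ be the smallest subtree of $T_i$ containing $A$, and let $\lca_i(A)$ be its root. A node with exactly one child in $T_i[A]$ is a \emph{unary} node of $A$. Suppressing the unary nodes of $T_i[A]$ gives the restriction $T_i|A$.

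\begin{definition}
A set $A\subseteq\leaves$ \emph{covers} the nodes and \emph{uses} the edges of $T_i[A]$. A family of disjoint sets \emph{overlaps} in $T_i$ if two of its members cover a common node of $T_i$. A set $A$ is \emph{compatible} if $T_1|A$ and $T_2|A$ are the same leaf-labeled tree.
\end{definition}

Subsets of compatible sets are compatible. The members of a partition are called its \emph{components}. A partition $\ptn$ of $\leaves$ is \emph{feasible} if its components are compatible and it overlaps in neither tree. Its cost is $|\ptn|-1$, and $\OPT$ is the least cost of a feasible partition. This is the formulation in~\cite{OSSSZ}. To obtain the rSPR distance, one first gives the root of each tree a new leaf as its sibling, with the same label in both trees.

The leaf sets that remain after deleting $k$ edges of a tree form a partition with at most $k+1$ components that does not overlap in that tree. Conversely, a non-overlapping partition with $k+1$ components arises from deleting $k$ edges: grow its subtrees until they contain all nodes, and delete the edges between them.

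\begin{observation}\label{obs:transfer}
Two disjoint subsets of a compatible set overlap in $T_1$ if and only if they overlap in $T_2$. Consequently, if a partition of $\leaves$ into compatible sets does not overlap in one of the trees, then each refinement of it that does not overlap in the other tree is feasible.
\end{observation}
\begin{proof}
Let $A',A''$ be disjoint subsets of a compatible set $A$. A node covered by both is internal, so it has degree at least two in both $T_i[A']$ and $T_i[A'']$. Its degree in $T_i$ is at most three. Hence $A'$ and $A''$ overlap in $T_i$ exactly when they use a common edge, that is, when some edge has leaves of both sets on both of its sides. This depends only on $T_i|A$.

For the second statement, consider two components of the refinement. If they lie in the same original component, the first statement applies. If not, they inherit non-overlap from the original partition.
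\end{proof}

\begin{observation}\label{obs:count}
The number of internal nodes of $T_i$ covered by $A$ is $|A|-1$ plus the number of unary nodes of $A$ in $T_i$. If a partition $\ptn$ of $\leaves$ does not overlap in $T_i$, then its components have at most $|\ptn|-1$ unary nodes in $T_i$ altogether.
\end{observation}
\begin{proof}
The tree $T_i|A$ has $|A|-1$ internal nodes, and $(n-1)-\sum_{A\in\ptn}(|A|-1)=|\ptn|-1$.
\end{proof}

\section{The Round-and-Repair Algorithm}\label{sec:alg}

Fix $\eps\in(0,1]$ and put $K=\lceil 53/\eps\rceil$. The algorithm is shown below, and the following subsections define its procedures.

\begin{center}\fbox{\begin{minipage}{.86\textwidth}
{\large\sc Round-and-Repair Algorithm}

\hrulefill
\begin{algorithmic}
\State {\sc Reduce}: delete leaves from common cherries and long common chains.
\State {\sc Make-Groups}: cut $T_2$ into groups of fewer than $2K$ leaves.
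\State {\sc Round}: solve \eqref{eq:clp} and sample a partition of each group; let $\ptn$ be their union.
\State {\sc Repair}: find a smallest refinement $\qtn$ of $\ptn$ that does not overlap in $T_1$.
\State {\sc Lift}: turn $\qtn$ into a solution of the original instance, and return it.
\end{algorithmic}
\end{minipage}}\end{center}

\subsection{{\sc Reduce} and {\sc Lift}}

The purpose of {\sc Reduce} is to ensure that $n=O(\OPT)$. The reductions are those of~\cite{AS,BS}, except that we leave longer chains. We include proofs because we have to lift solutions that are not optimal.

\begin{definition}
A \emph{common cherry} is a pair of leaves that are siblings in both trees. A \emph{common chain} of length $m$ is a sequence of leaves $\ell_1,\dots,\ell_m$ such that, in both trees, the parent of $\ell_j$ is a child of the parent of $\ell_{j+1}$ for all $j<m$. In each tree, the path formed by these parents is the \emph{spine} of the chain. An instance is \emph{reduced} if it has no common cherry and no common chain of length $10$.
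\end{definition}

As long as the instance is not reduced, {\sc Reduce} deletes one leaf of a common cherry or the last leaf of a common chain of length $10$, and restricts both trees to the remaining leaves. This cannot increase $\OPT$, since a feasible partition stays feasible when a leaf is removed. {\sc Lift} undoes the deletions in reverse order, using the next lemma.

\begin{lemma}\label{lem:lift}
A feasible partition for the instance after one deletion can be converted, in polynomial time, into a feasible partition of no greater cost for the instance before the deletion.
\end{lemma}
\begin{proof}
For a common cherry, add the deleted leaf to the component of its sibling. The component stays compatible, and the only internal node that it newly covers in each tree is the parent of the cherry, which no other component covers.

For a chain, let $S=\{\ell_1,\dots,\ell_9\}$ be the remaining leaves, and let $v_1,\dots,v_9$ denote their spine in either tree. For any $j\in\{2,\dots,9\}$, we recover the larger instance by attaching a new leaf to the middle of the edge $v_{j-1}v_j$ in both trees and then renaming the leaves of the chain in order.

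Suppose first that some component $A$ contains three leaves $\ell_a,\ell_b,\ell_c$ with $a<b<c$. Attach the new leaf to $v_{b-1}v_b$ and add it to $A$. Since $A$ uses this edge in both trees, no overlap is created. In both $T_1|A$ and $T_2|A$, the new leaf is attached to the first edge of the path from the neighbor of $\ell_b$ to $\ell_a$. So the component stays compatible.

Otherwise, at least five components meet $S$. A component that meets both $S$ and its complement covers $v_1$ or $v_9$ in $T_1$, so at least three components are contained in $S$. Remove the leaves of $S$ from all components, which lowers the number of components by at least three. A component that now covers a spine node in $T_i$ uses the whole spine, so there is at most one. For $i=1,2$ in turn, split this component, if it exists, at a spine edge of $T_i$. By Observation~\ref{obs:transfer} this creates no overlap. No spine node is covered any more, so we may add the compatible set $S$ as a component. The result is feasible, has no more components than before, and falls under the first case.
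\end{proof}

\begin{lemma}\label{lem:size}
A reduced instance with $n\ge2$ satisfies $n\le42\,\OPT$.
\end{lemma}
\begin{proof}
Let $k=\OPT$. There is no common cherry, so $k\ge1$. Let $F$ be the forest of the trees $T_1|A=T_2|A$, where $A$ ranges over an optimal partition. It has $n-k-1$ internal nodes. Each edge of $F$ corresponds to a path in $T_1$ and a path in $T_2$. Call the edge \emph{long} if either path has an interior node. By Observation~\ref{obs:count}, the number $D$ of long edges is at most $2k$.

Call an internal node of $F$ \emph{special} if it is the upper end of a long edge or has no leaf as a child. A node with two leaves as children is the upper end of a long edge, as there is no common cherry. In a binary forest such nodes are at least as numerous as internal nodes with no leaf child. So there are at most $2D$ special nodes.

Every other internal node has one leaf child and one internal child, and following internal children from it leads to a first special node. The non-special nodes that lead to the same special node form a path, and their leaf children form a common chain. There are thus at most nine of them. Hence $n-k-1\le10\cdot2D\le40k$.
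\end{proof}

From here to the end of Section~\ref{sec:analysis}, the symbols $T_1,T_2,\leaves,n$ and $\OPT$ refer to the reduced instance unless stated otherwise.

\subsection{\sc Make-Groups}

While at least $K$ leaves are unassigned, {\sc Make-Groups} takes a lowest node of $T_2$ that has at least $K$ unassigned leaves below it, and makes these leaves a \emph{group}. Any leaves left at the end form one more group.

Every group has fewer than $2K$ leaves. The groups are the leaf sets obtained by deleting the edges of $T_2$ just above the chosen nodes, and there are at most $n/K$ such edges. In particular, the groups do not overlap in $T_2$.

\subsection{\sc Round}

A \emph{configuration} of a group $g$ is a partition of $g$ into compatible sets that overlaps in neither tree. It covers a node, or uses an edge, if one of its components does. Let $\conf_g$ be the set of configurations of $g$. A configuration is determined by the edges of $T_2|g$ that it uses, so $|\conf_g|\le2^{4K}$. Consider the linear program
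\begin{equation}\tag{CLP}\label{eq:clp}
\begin{array}{lll}
\text{minimize}&\sum_g\sum_{C\in\conf_g}|C|\,x_{g,C}-1,\\[3pt]
\text{s.t.}&\sum_{C\in\conf_g}x_{g,C}=1&\text{for all groups }g,\\[3pt]
&\sum_g\sum_{C\in\conf_g:\,C\text{ covers }v}x_{g,C}\le1&\text{for all }v\in V_1,\\[3pt]
&x\ge0.
\end{array}
\end{equation}
{\sc Round} computes an optimal solution $x$. Independently for each group $g$, it picks one configuration, choosing $C$ with probability $x_{g,C}$. The union $\ptn$ of these configurations is a partition of $\leaves$ into compatible sets that does not overlap in $T_2$.

\begin{lemma}\label{lem:lpvalue}
The optimal value of \eqref{eq:clp} is at most $\OPT+n/K$.
\end{lemma}
\begin{proof}
Split the components of an optimal partition at the edges of $T_2$ deleted by {\sc Make-Groups}. Each edge is used by at most one component, so this adds at most $n/K$ components. The new partition is feasible by Observation~\ref{obs:transfer}. It consists of one configuration for each group, and thus gives an integral solution to \eqref{eq:clp}.
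\end{proof}

\subsection{\sc Repair}

Label each leaf with its component in $\ptn$. Fitch's algorithm~\cite{Fitch} (see also~\cite{SS}) extends any labeling of the leaves of a binary tree to all nodes so as to minimize the number of edges whose ends have different labels. It takes $O(n^2)$ time. {\sc Repair} applies it to $T_1$, deletes those edges, and returns the nonempty leaf sets of the resulting forest.

\begin{lemma}\label{lem:repair}
Among the refinements of $\ptn$ that do not overlap in $T_1$, {\sc Repair} returns one with the fewest components.
\end{lemma}
\begin{proof}
The output is such a refinement. Any such refinement with $k+1$ components arises from deleting $k$ edges of $T_1$, and so yields a labeling in which at most $k$ edges have differently labeled ends. Hence {\sc Repair} deletes at most $k$ edges.
\end{proof}

\subsection{Correctness of the algorithm}

\begin{theorem}\label{thm:correct}
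The output of the Round-and-Repair Algorithm is feasible for the original instance, and its cost is at most $|\qtn|-1$.
\end{theorem}
\begin{proof}
The partition $\qtn$ is feasible for the reduced instance by Observation~\ref{obs:transfer}. Now apply Lemma~\ref{lem:lift} to each deletion.
\end{proof}

\section{Proof of the approximation guarantee}\label{sec:analysis}

By Lemma~\ref{lem:repair}, it suffices to exhibit one small refinement of $\ptn$ that does not overlap in $T_1$. We do so by awarding each covered node of $T_1$ to one of the groups whose configurations cover it. We first study the rule that decides a single node. We then bound the probability of a cut at a given edge, and finally sum over the edges.

\subsection{The contest for a node}

For $a\in[0,1]$ define
\[
\theta(a)=\begin{cases}\dfrac{a}{4(1-a)}&\text{if }a\le\frac12,\\[8pt]\dfrac34-\dfrac1{4a}&\text{if }a\ge\frac12,\end{cases}
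\qquad\qquad H(a)=a\,\theta(a).
\]
The function $\theta$ is continuously differentiable and strictly increasing, and
\begin{equation}\label{eq:H}
\begin{array}{lll}
4H(a)=\frac{a^2}{1-a}=\frac1{1-a}-1-a,\quad&4H'(a)=\frac1{(1-a)^2}-1\quad&\text{for }a\le\frac12,\\[4pt]
4H(a)=3a-1,&4H'(a)=3&\text{for }a\ge\frac12.
\end{array}
\end{equation}
These formulas give, for all $a\in[0,1]$,
\begin{equation}\label{eq:easy}
0\le\theta(a)\le a,\qquad0\le H'(a)\le\tfrac34,\qquad(1-a)H'(a)\le a.
\end{equation}

\begin{definition}
Let the groups have weights $a_g\ge0$ with $\sum_ga_g\le1$. In a \emph{contest} with these weights, each group $g$ is \emph{present} with probability $a_g$. Its \emph{class} is \emph{high} with probability $\theta(a_g)$ and \emph{low} otherwise, and it has a \emph{ticket} that is uniform in $[0,1]$. All these choices are independent. A high group \emph{beats} a low group, and within a class the smaller ticket beats the larger. The \emph{winner} is the present group, if any, that beats all other present groups.
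\end{definition}

Suppose that $g$ is replaced by a \emph{challenger} that is high with probability $\sigma$ and has a uniform ticket. Let $W_g(\sigma)$ be the probability that the challenger beats all present groups other than $g$. Put
\[
\omega_g=W_g(\theta(a_g)),\qquad M_g=W_g(H'(a_g)),\qquad Z_g=\prod_{h\ne g}(1-a_h).
\]
Since $W_g$ is affine and $H'(a)=\theta(a)+a\theta'(a)$, we have
\begin{equation}\label{eq:switch}
M_g-\omega_g=a_g\,\theta'(a_g)\bigl(W_g(1)-W_g(0)\bigr).
\end{equation}
The function $\theta$ is chosen to make the last part of the following lemma true.

\begin{lemma}\label{lem:contest}
In every contest, and for every group $g$:
\begin{enumerate}
\item[(a)] $M_g\le1$ and $M_g-Z_g\le\frac12$;
\item[(b)] $2\omega_g-Z_g\le\frac54$;
\item[(c)] $M_g-Z_g+M_h\le\frac54$ for every group $h\ne g$.
\end{enumerate}
\end{lemma}
\begin{proof}
The challenger beats a single opponent that is high with probability $\sigma'$ with probability $(1+\sigma-\sigma')/2$. So it beats any nonempty set of opponents with probability at most $(1+\sigma)/2$, and
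\[
W_g(\sigma)\le Z_g+(1-Z_g)\frac{1+\sigma}2.
\]
Also $1-Z_g\le\sum_{h\ne g}a_h\le1-a_g$. With \eqref{eq:easy} this gives
\[
M_g-Z_g\le\tfrac12(1-a_g)(1+H'(a_g))\le\tfrac12,\qquad
2\omega_g-Z_g\le1+(1-Z_g)\theta(a_g)\le1+(1-a_g)a_g\le\tfrac54.
\]
As $M_g$ is a probability, (a) and (b) follow.

For (c), let $p=\max(a_g,a_h)$, $q=\min(a_g,a_h)$ and $r=1-p-q$. Note that $q\le\frac12$. Let $R$ be the probability that no group other than $g$ and $h$ is present. Then $1-r\le R\le1$ and $Z_g\ge(1-p)R$.

Given that no third group is present, the challengers that replace the groups of weight $p$ and $q$ succeed with probabilities
\[
1-\tfrac12\bigl(q+H(q)-qH'(p)\bigr)\qquad\text{and}\qquad1-\tfrac12\bigl(p+H(p)-pH'(q)\bigr),
\]
respectively. Given that a third group is present, the first succeeds with probability at most $\frac12(1+H'(p))$. The second succeeds with probability at most $\frac12(1+H'(q)-H(p))$: with probability $H(p)$ the group of weight $p$ is present and high, and then the bound $\frac12(1+H'(q))$ drops to $\frac12H'(q)$. Therefore $M_g-Z_g+M_h\le RE_0+(1-R)E_1$, where
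\begin{align*}
E_0&=1+\tfrac12\bigl(p-q+qH'(p)+pH'(q)-H(p)-H(q)\bigr),\\
E_1&=1+\tfrac12\bigl(H'(p)+H'(q)-H(p)\bigr).
\end{align*}

Set
\[
u=1-q,\qquad s=\max(1-p,\tfrac12),\qquad d=2s-1,\qquad
\Delta=\frac1{s^2}+\frac1{u^2}-4=\frac1{u^2}-\frac{d(2s+1)}{s^2}.
\]
Substituting \eqref{eq:H}, we find $8E_0-10=-r/u^2$ if $p\ge\frac12$. If $p\le\frac12$, we find $8E_0-10=4(p-q)-r/s^2-r/u^2$, and here $p-q=r-d$. Thus in both cases
\[
8E_0-10=-4d-r\Delta,\qquad\text{and also}\qquad8E_1-10=\Delta-4H(p).
\]
The expression $RE_0+(1-R)E_1$ is affine in $R$, so it suffices to bound it by $\frac54$ at $R=1$ and at $R=1-r$. These two bounds read
\begin{equation}\label{eq:two}
-r\Delta\le4d\qquad\text{and}\qquad r\bigl(r\Delta-4H(p)\bigr)\le4(1-r)d.
\end{equation}
We will use that $r/u^2=r/(r+p)^2\le1/(4p)$ for $p>0$.

If $p\ge\frac12$, then $d=0$ and $0\le r\Delta=r/u^2\le\frac12\le4H(p)$, which proves \eqref{eq:two}.

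If $p<\frac12$, then $d=1-2p$ and $r\le s\le u$. The first inequality holds because $-r\Delta\le d(2s+1)/s\le4d$. For the second, $(2s+1)/s^2\ge2/u^2$ gives $\Delta\le(1-2d)/u^2=(4p-1)/u^2$. If $p\le\frac14$, then $\Delta\le0$ and we are done. Otherwise $r\Delta\le1-1/(4p)\le\frac12$, and so
\[
r\bigl(r\Delta-4H(p)\bigr)\le r\Bigl(\frac12-\frac{p^2}{1-p}\Bigr)=\frac r{1-p}\cdot\frac{1+p}2\cdot d\le d\le4pd\le4(1-r)d.\qedhere
\]
\end{proof}

\subsection{The probability of a cut}\label{subsec:pieces}

Let $x$ be any feasible solution to \eqref{eq:clp}, and let $\ptn$ be sampled from $x$ as in {\sc Round}. In the rest of this section all nodes and edges belong to $T_1$, and we say that a group covers a node or uses an edge if its \emph{sampled configuration} does. Define
\[
a_g(v)=\Pr[g\text{ covers }v],\qquad c_g(e)=\Pr[g\text{ uses }e],\qquad a(v)=\sum_ga_g(v),\qquad c(e)=\sum_gc_g(e).
\]
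Then $a(v)\le1$, with equality at the leaves.

For each group $g$, draw a ticket $U_g$ and a number $Y_g$, uniformly from $[0,1]$ and independently of everything else. The same numbers are used at all nodes. At node $v$, group $g$ is present if it covers $v$, and is high if $Y_g<\theta(a_g(v))$. This is a contest with weights $a_g(v)$, and its winner \emph{wins} $v$.

\begin{definition}
An edge is \emph{kept} if some group uses it and wins both of its ends. The \emph{pieces} are the connected components of the forest formed by the covered nodes and the kept edges. The \emph{top} of a piece is its highest node, and $N$ is the number of pieces.
\end{definition}

The pieces are disjoint subtrees of $T_1$, and every leaf lies in one. Since a configuration does not overlap in $T_1$, each piece is contained in $T_1[A]$ for a single $A\in\ptn$. The nonempty leaf sets of the pieces therefore form a refinement of $\ptn$ that does not overlap in $T_1$. By Lemma~\ref{lem:repair},
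\begin{equation}\label{eq:QN}
|\qtn|\le N.
\end{equation}

\begin{lemma}\label{lem:edge}
Let $e$ be the edge between a node $w$ and its parent $v$, and put $\alpha=a(v)-c(e)$ and $\gamma=a(w)-c(e)$. Then
\[
\Pr[w\text{ is the top of a piece}]\le\gamma+\tfrac14\alpha+\tfrac14\bigl(1-a(w)\bigr).
\]
\end{lemma}
\begin{proof}
Put $\alpha_g=a_g(v)-c_g(e)$ and $\gamma_g=a_g(w)-c_g(e)$. We deform the contest at $w$ into the contest at $v$ as a time $\tau$ runs from $0$ to $1$. Give each group an independent uniform time $\xi_g\in[0,1]$. Before time $\xi_g$, group $g$ is present if it covers $w$. From time $\xi_g$ on, it is present if it covers $v$. Its ticket is $U_g$ throughout, and it is high at time $\tau$ if $Y_g<\theta(a_g^\tau)$, where
\[
a_g^\tau=(1-\tau)a_g(w)+\tau a_g(v).
\]
At each fixed time $\tau$ this is a contest with weights $a_g^\tau$. We write $\omega_g,M_g,Z_g$ and $W_g$ for its quantities, leaving the dependence on $\tau$ implicit.

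Each group changes class at most once, at a time $\eta_g$. Almost surely all the times $\xi_g$ and $\eta_g$ are distinct and lie in $(0,1)$. Consider the following events for a group $g$.
\begin{description}
\item[Departure:] $g$ covers $w$, does not use $e$, and at time $\xi_g$ beats all other present groups.
\item[Arrival:] $g$ covers $v$, does not use $e$, and at time $\xi_g$ beats all other present groups, of which there is at least one.
\item[Switch:] $g$ changes class and is present at time $\eta_g$, and at that time it would beat all other present groups if it were high, but not if it were low.
\end{description}
If $w$ is the top of a piece, then one of these events occurs for some group. To see this, let $g$ be the winner of $w$. If $g$ is the winner at all times, then it wins $v$. As $e$ is not kept, $g$ does not use $e$, and so $g$ has a departure. Otherwise, consider the first time at which $g$ stops being the winner. Either $g$ ceases to be present, which is a departure, or another group becomes present and takes over, which is an arrival, or a change of class causes the takeover, which is a switch.

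We now compute the probabilities by conditioning on $\xi_g$ or $\eta_g$, which does not affect the other groups. A departure of $g$ has probability $\int_0^1\gamma_g\omega_g\,d\tau$, and an arrival has probability $\int_0^1\alpha_g(\omega_g-Z_g)\,d\tau$. A change of class occurs at time $\tau$ with density $|\alpha_g-\gamma_g|\,\theta'(a_g^\tau)$. Given this, $g$ is present with probability $a_g^\tau$, and its class is decisive with probability $W_g(1)-W_g(0)$. By \eqref{eq:switch}, a switch has probability $\int_0^1|\alpha_g-\gamma_g|(M_g-\omega_g)\,d\tau$.

Write $z^+=\max(z,0)$. The three integrands, summed over all groups, add up to
\[
\sum_g\min(\alpha_g,\gamma_g)\,(2\omega_g-Z_g)+\sum_g(\alpha_g-\gamma_g)^+(M_g-Z_g)+\sum_h(\gamma_h-\alpha_h)^+M_h.
\]
Let $\kappa=\sum_g\min(\alpha_g,\gamma_g)$. The first sum is at most $\frac54\kappa$ by Lemma~\ref{lem:contest}(b). The coefficients of the second and third sums have totals $\alpha-\kappa$ and $\gamma-\kappa$, and no group has a positive coefficient in both. Pair off a mass of $\min(\alpha,\gamma)-\kappa$ between these two sums and apply Lemma~\ref{lem:contest}(c) to the pairs. Apply Lemma~\ref{lem:contest}(a) to the mass that is left. For every $\tau$, this bounds the total by
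\[
\tfrac54\min(\alpha,\gamma)+\tfrac12(\alpha-\gamma)^++(\gamma-\alpha)^+=\gamma+\tfrac14\alpha+\tfrac14(\alpha-\gamma)^+.
\]
Finally, $(\alpha-\gamma)^+=(a(v)-a(w))^+\le1-a(w)$.
\end{proof}

\subsection{The expected cost}

\begin{proposition}\label{prop:round}
If $x$ is a feasible solution to \eqref{eq:clp} with objective value $\lambda$, then $\E[N]-1\le\frac54\lambda$.
\end{proposition}
\begin{proof}
Each tree $T_1[A]$ has one more node than it has edges, so
\[
\lambda+1=\E|\ptn|=\sum_va(v)-\sum_ec(e).
\]
Write $\alpha_e$ and $\gamma_e$ for the quantities of Lemma~\ref{lem:edge}, and let $v_0$ be the root. Every node except $v_0$ is the lower end of one edge, so
\[
\sum_e\gamma_e=\lambda+1-a(v_0).
\]
Each of the $n-1$ internal nodes is the upper end of two edges, and $a(v)=1$ at the $n$ leaves, so
\[
\sum_e\alpha_e=\lambda+1+\sum_{v\notin\leaves}a(v)-n=\lambda-\sum_v\bigl(1-a(v)\bigr).
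\]
The root is the top of a piece with probability at most $a(v_0)$. Summing Lemma~\ref{lem:edge} over all edges gives
\[
\E[N]\le a(v_0)+\sum_e\gamma_e+\tfrac14\sum_e\alpha_e+\tfrac14\sum_v\bigl(1-a(v)\bigr)=\lambda+1+\tfrac14\lambda.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$, MAF on two rooted binary trees with $n$ leaves has a deterministic $(5/4+\eps)$-approximation algorithm with running time $2^{O(1/\eps)}n^{O(1)}$.
\end{theorem}
\begin{proof}
If the reduced instance has a single leaf, then the output has cost $0$. Otherwise \eqref{eq:QN}, Proposition~\ref{prop:round} and Lemmas~\ref{lem:lpvalue} and~\ref{lem:size} give
\[
\E|\qtn|-1\le\frac54\Bigl(1+\frac{42}K\Bigr)\OPT\le\Bigl(\frac54+\eps\Bigr)\OPT.
\]
The optimum of the reduced instance is at most that of the original one, so by Theorem~\ref{thm:correct} the claimed ratio holds in expectation. Appendix~\ref{app:time} removes the randomness and bounds the running time.
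\end{proof}

\section{A $3/2$-approximation in quadratic time}\label{sec:fast}

We now replace everything before {\sc Repair} by a single dynamic program. Let $\un(A)$ be the number of unary nodes of $A$ in $T_1$, and for a family $\ptn$ of sets put
\[
\Phi(\ptn)=\sum_{A\in\ptn}\bigl(1+\tfrac12\un(A)\bigr).
\]
Call a partition of a set of leaves \emph{admissible} if its components are compatible and it does not overlap in $T_2$. The algorithm finds an admissible partition of $\leaves$ that minimizes $\Phi$, and applies {\sc Repair} to it. The result is feasible by Observation~\ref{obs:transfer}.

\begin{lemma}\label{lem:half}
Every partition $\ptn$ of $\leaves$ has a refinement with at most $\Phi(\ptn)$ components that does not overlap in $T_1$.
\end{lemma}
\begin{proof}
Order the components uniformly at random, and let each covered node of $T_1$ be won by the first component that covers it. The maximal connected sets of nodes with the same winner are disjoint subtrees, and their nonempty leaf sets refine $\ptn$. We count their tops.

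Let $w$ be a top, won by $A$. At most $|\ptn|$ tops have $w=\lca_1(A)$. For any other top, $A$ covers the parent $v$ of $w$, so $v$ is won by an earlier component $B$. This component does not cover $w$, or $A$ would not have won $w$. Hence $v$ is a unary node of $B$, and the pair $(B,v)$ determines $w$.

A given pair $(B,v)$ arises in this way only if $v$ is covered by at least two components and $B$ is the first of them. This has probability at most $\frac12$. So the expected number of tops is at most $\Phi(\ptn)$.
\end{proof}

The dynamic program is a variant of the one for maximum agreement subtrees~\cite{SW}.

\begin{lemma}\label{lem:dp}
An admissible partition of $\leaves$ that minimizes $\Phi$ can be found in $O(n^2)$ time.
\end{lemma}
\begin{proof}
For $v\in V_2$, let $f(v)$ be the minimum of $\Phi$ over admissible partitions of $\leaves(v)$. For $u\in V_1$ and $v\in V_2$, consider the admissible partitions of $\leaves(v)$ with a marked component $A\subseteq\leaves(u)$ such that no other component covers a node on the path from $\lca_2(A)$ to $v$. Charge the unmarked components as in $\Phi$. Charge $A$ only $\frac12$ for each node that has exactly one child in the union of the paths from $u$ to $A$. Let $m(u,v)$ be the least total charge, or $\infty$ if there is no such partition.

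In any admissible partition, a component $A$ for which $\lca_2(A)$ has least depth can be marked. The best $u$ for a given $A$ is $\lca_1(A)$. Hence
\[
f(v)=1+\min_{u\in V_1}m(u,v).
\]
If $u$ and $v$ are leaves, then $m(u,v)$ is $0$ if their labels agree and $\infty$ otherwise. In all other cases, writing $u_1,u_2$ and $v_1,v_2$ for the children where they exist, $m(u,v)$ is the least of the following values over $j\in\{1,2\}$:
\[
m(u_j,v)+\tfrac12,\qquad m(u,v_j)+f(v_{3-j}),\qquad m(u_1,v_j)+m(u_2,v_{3-j}).
\]
Indeed, no unmarked component covers $v$, so each lies below one child of $v$. The first value accounts for $A\subseteq\leaves(u_j)$ and the second for $A\subseteq\leaves(v_j)$. If neither holds for any $j$, then $u=\lca_1(A)$ and $v=\lca_2(A)$. In that case $A$ is compatible exactly when the children of $u$ and of $v$ divide it into the same two compatible sets, which gives the third value. Conversely, each of the three combinations yields a valid marked partition with the stated charge.

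Processing $v$ bottom-up, and $u$ bottom-up for each $v$, fills the tables in $O(n^2)$ time. The partition is recovered by backtracking.
\end{proof}

We compare the minimum of $\Phi$ with the relaxation of MAF introduced in~\cite{OSSSZ}, which has a variable for each nonempty compatible set $A$:
\begin{equation}\tag{LP}\label{eq:lp}
\begin{array}{lll}
\text{minimize}&\sum_Ax_A-1,\\[3pt]
\text{s.t.}&\sum_{A\ni\ell}x_A=1&\text{for all }\ell\in\leaves,\\[3pt]
&\sum_{A\text{ covers }v}x_A\le1&\text{for all internal nodes $v$ of $T_1$ and $T_2$},\\[3pt]
&x\ge0.
\end{array}
\end{equation}
Its optimal value $\lambda^*$ is at most $\OPT$.

\begin{lemma}\label{lem:gap}
Some admissible partition $\ptn$ of $\leaves$ has $\Phi(\ptn)-1\le\frac32\lambda^*$.
\end{lemma}
\begin{proof}
Let $x$ be a rational optimal solution. Summing the constraints for the internal nodes of $T_1$ and using Observation~\ref{obs:count} gives $\sum_Ax_A(|A|-1+\un(A))\le n-1$. Since $\sum_Ax_A|A|=n$, it follows that $\sum_Ax_A\un(A)\le\lambda^*$.

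We decompose $x$ by the usual greedy coloring of subtrees of a tree. Choose a positive integer $k$ such that $kx$ is integral, and take $kx_A$ copies of each $T_2[A]$. Process the copies in order of nondecreasing depth of their roots. Every earlier copy that meets the current one contains its root, so there are at most $k-1$ such copies. We can therefore color the copies with $k$ colors so that copies of the same color are disjoint. Each leaf lies in exactly $k$ copies, so every color class is an admissible partition of $\leaves$. The average of $\Phi$ over the classes is $\sum_Ax_A(1+\frac12\un(A))\le1+\frac32\lambda^*$.
\end{proof}

Lemmas~\ref{lem:repair}, \ref{lem:half}, \ref{lem:dp} and~\ref{lem:gap} together prove the following.

\begin{theorem}\label{thm:fast}
A feasible partition of cost at most $\frac32\lambda^*\le\frac32\OPT$ can be found deterministically in $O(n^2)$ time. In particular, the integrality gap of \eqref{eq:lp} is at most $3/2$.
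\end{theorem}

Theorem~\ref{thm:main} uses a different linear program, so it does not show that the lower bound of $5/4$ from~\cite{OSSSZ} is the true gap of \eqref{eq:lp}. We leave that question open.

\section{Unrooted trees and more than two trees}\label{sec:general}

Now let $T_1,\dots,T_t$ be binary trees on $\leaves$, either all rooted or all unrooted. In an unrooted binary tree every internal node has degree three, and $T_i|A$ is obtained from $T_i[A]$ by suppressing all nodes of degree two. A set is compatible if its $t$ restrictions agree. A partition is feasible if its components are compatible and it overlaps in none of the trees, and its cost is again the number of components minus one. Observation~\ref{obs:transfer} holds for any two of the trees, with the same proof.

\begin{theorem}\label{thm:general}
For all fixed $t\ge2$ and $\eps>0$, MAF on $t$ rooted or $t$ unrooted binary trees has a deterministic polynomial-time $\bigl(\frac{t+3}4+\eps\bigr)$-approximation algorithm. In particular, the TBR distance can be approximated within $5/4+\eps$.
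\end{theorem}
\begin{proof}
We may assume that the trees are not all equal. We go through the procedures in turn.

\emph{Reducing.} Cherries and chains must now be common to all trees. In an unrooted tree, a cherry is a pair of leaves with the same neighbor, and a chain is a sequence of leaves whose neighbors are distinct and form a path in that order. We delete the last leaf of common chains of length $2t+6$. The proof of Lemma~\ref{lem:lift} changes only in its final count: at least $t+3$ components meet the $2t+5$ remaining leaves $S$, and at least $t+1$ are contained in $S$. These pay for $t$ splits and for the new component $S$. So the reduced instance has the same optimum $k\ge1$.

In the proof of Lemma~\ref{lem:size}, the rooted case now has $D\le tk$ long edges. An unrooted tree has $n-2$ internal nodes, and at least $n-2(k+1)$ of them correspond to internal nodes of $F$, so there $D\le2tk$. In the unrooted case, orient each tree of $F$ away from one of its leaves, so that every internal node has two children. In both cases the argument of Lemma~\ref{lem:size} shows that $F$ has at most $(2t+6)\cdot2D$ internal nodes. Hence $n=O(t^2k)$.

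\emph{Rounding.} If the trees are unrooted, root each one at a new node that subdivides an arbitrary edge. This does not change which sets overlap, and we continue to use unrooted compatibility. Form the groups in $T_t$. Require configurations to consist of compatible sets and to overlap in none of the trees, and impose the node constraints of \eqref{eq:clp} in each of $T_1,\dots,T_{t-1}$. As in Lemma~\ref{lem:lpvalue}, the optimal value $\lambda$ is at most $k+n/K$. Sample $\ptn$ as before.

\emph{Repairing.} For each $j<t$, apply {\sc Repair} to $\ptn$ in $T_j$. Call the result $\qtn_j$, and let $N_j\ge|\qtn_j|$ be the corresponding number of pieces. The proof of Proposition~\ref{prop:round} involves only one tree and makes no use of compatibility, so $\E[N_j-|\ptn|]\le\lambda/4$.

Let $A\in\ptn$. By Observation~\ref{obs:transfer}, the components of $\qtn_j$ inside $A$ do not overlap in $T_t$. They are therefore obtained by deleting edges of $T_t[A]$, one fewer than their number. Delete these edges for all $j$ and $A$ simultaneously. This gives a partition $\qtn$ that refines every $\qtn_j$, does not overlap in $T_t$, and satisfies
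\begin{equation}\label{eq:many}
|\qtn|\le|\ptn|+\sum_{j<t}\bigl(N_j-|\ptn|\bigr).
\end{equation}
Two components of $\qtn$ inside the same component of $\ptn$ overlap in no tree, by Observation~\ref{obs:transfer}. Two that lie in different components of $\ptn$ also lie in different components of $\qtn_j$, and so do not overlap in $T_j$. Thus $\qtn$ is feasible.

The right-hand side of \eqref{eq:many} has expectation at most $1+\frac{t+3}4\lambda$, and $\lambda\le(1+O(t^2/K))k$. A sufficiently large $K=O(t^3/\eps)$ gives the claimed ratio in expectation. The method of Appendix~\ref{app:time}, applied to the right-hand side of \eqref{eq:many}, makes the algorithm deterministic.
\end{proof}

\appendix

\section{Derandomization and the running time}\label{app:time}

{\sc Reduce}, {\sc Make-Groups}, {\sc Repair} and {\sc Lift} take polynomial time. The program \eqref{eq:clp} has $2^{O(K)}n$ variables and, apart from nonnegativity, $O(n)$ constraints with coefficients in $\{0,1\}$. So it can be written down and solved in time $2^{O(K)}n^{O(1)}$, and a basic optimal solution $x$ has $O(n)$ nonzero entries, each with polynomially many bits.

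We replace the sampling in {\sc Round} by the method of conditional expectations, applied to the number $N$ of pieces from Section~\ref{subsec:pieces}. The thresholds $\theta(a_g(v))$ are computed once from $x$ and are not changed afterwards. Suppose that the configurations of some groups have been fixed. The groups are still independent, and $N$ is the number of covered nodes minus the number of kept edges. A node $v$ is covered with probability $1-\prod_g\Pr[g\text{ does not cover }v]$.

The probability that an edge $e=vw$ is kept is the sum over $g$ of the probability that $g$ uses $e$ and wins both $v$ and $w$. To compute a term, condition on $g$ using $e$, on its classes at $v$ and $w$ (at most four cases), and on $U_g=z$. For $h\ne g$, consider the probability that $h$ is absent or beaten by $g$ at each of $v$ and $w$. Given the configuration and the two classes of $h$, this event is certain, impossible, or equivalent to $U_h>z$. Its probability is therefore an explicit affine function of $z$. We multiply these functions over all $h\ne g$ and integrate the resulting polynomial over $[0,1]$.

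Thus the conditional expectation of $N$ can be computed exactly in polynomial time. Fix the groups one at a time, each time choosing a configuration in the support of $x$ that does not increase it. At the end $\ptn$ is fixed, and the expectation of $N$ over the numbers $U_g$ and $Y_g$ is at most $1+\frac54\lambda$, where $\lambda$ is the value of $x$. By \eqref{eq:QN}, {\sc Repair} returns a partition of cost at most $\frac54\lambda$. This completes the proof of Theorem~\ref{thm:main}.

\section{A lower bound for independent rounding}

The factor $\frac54$ in the bound $\E|\qtn|-1\le\frac54\lambda$ cannot be lowered for general groups and feasible solutions to \eqref{eq:clp}. Let $T_1$ be a binary tree whose leaves form $m\ge2$ sibling pairs. Let each of two groups $g$ and $h$ contain one leaf of every pair, and let $T_2$ consist of a root with the subtrees $T_1|g$ and $T_1|h$. Let each group stay whole with probability $\frac12$ and split into singletons otherwise. This is a feasible solution to \eqref{eq:clp} of value $m$.

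Every labeling considered by {\sc Repair} has an edge with differently labeled ends in each sibling pair, and one leaf of each pair must end up as a singleton. If a group stays whole, the repaired partition has $m+1$ components. If neither does, which has probability $\frac14$, it has $2m$. The expected cost is $\frac34m+\frac14(2m-1)=\frac54m-\frac14$. This example limits only the random rounding step, and does not rule out a better ratio for MAF.

\end{document}
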